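\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{main}{Sensitive Dependence at Zero Noise}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title{Sensitive dependence of stationary measures at zero noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real polynomial that is topologically exact on its core interval, has an absolutely continuous invariant probability measure with positive Lyapunov exponent, and is not stochastically stable. The noise is additive and uniformly distributed in a symmetric interval. As the noise level tends to zero, the stationary measure accumulates both on the absolutely continuous measure and on the Dirac mass at a repelling fixed point. This divergence can be produced along any prescribed sequence of noise levels, by an arbitrarily small perturbation of one postcritically finite polynomial.
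\end{abstract}

\maketitle

\section{Introduction}

A basic test for the statistical description of a dynamical system is whether it survives a small amount of noise. Adding an independent error of size at most~$\eps$ at each iteration produces a Markov chain. The system is \emph{stochastically stable} if the stationary measures of this chain approach its physical measure as $\eps\to0$. Uniformly hyperbolic attractors have this property~\cite{Kif88}, and its extent among non-uniformly hyperbolic systems is a central theme of~\cite{BDV05,Via98}.

For smooth interval maps with critical points, stochastic stability has been proved under successively weaker hypotheses on the critical orbits. Katok and Kifer~\cite{KK86} treated Misiurewicz maps. Benedicks and Young~\cite{BY92}, Tsujii~\cite{Tsu92}, and Baladi and Viana~\cite{BV96} treated Collet--Eckmann maps with slow recurrence. The strongest result we know is due to Shen~\cite{She13}, who only needs $\sum_n|Df^n(v)|^{-1}<+\infty$ for each critical value~$v$. See also~\cite{AA03} for criteria stated in terms of random orbits, and~\cite{SvS13} for maps with a neutral fixed point.

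All of these hypotheses on the critical orbits imply that there is an absolutely continuous invariant probability measure, or \emph{acip}. This leaves the question of whether the acip alone suffices: \emph{Is every topologically exact smooth interval map with non-flat critical points and an acip stochastically stable?} For piecewise expanding maps there are counterexamples, due to Keller~\cite{Kel82} and Blank and Keller~\cite{BK97}. They rely on a periodic turning point at which the map is not smooth. To our knowledge the smooth case has remained open. In this article we show that the answer is negative, even for polynomials and for symmetric noise.

Let $X$ be a compact interval and $f$ a continuous map sending~$X$ into its interior. For small $\eps>0$ consider the Markov chain
\begin{equation}\label{e:chain}
x_{n+1}=f(x_n)+\omega_n,
\end{equation}
where the $\omega_n$ are independent and uniformly distributed in $[-\eps,\eps]$. When this chain has a unique stationary probability measure, we denote it by~$\mu_{f,\eps}$. Convergence of measures always refers to the weak* topology. The map~$f$ is \emph{topologically exact} on $K=f(X)$ if every non-degenerate subinterval of~$K$ is mapped onto~$K$ by some iterate.

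We work with the family
\begin{equation}\label{e:family}
f_v(x)=v_1-(v_1-v_2)(9x^8-8x^9),\qquad v=(v_1,v_2)\in\R^2 .
\end{equation}
Its critical points are $0$, of order~$8$, and $1$, of order~$2$. The corresponding critical values are $v_1$ and~$v_2$.

\begin{main}
There are a parameter $v_*$ and a compact interval~$X$ with the following property. For every sequence $(\eps_j)$ of positive numbers tending to~$0$, there is~$v$ arbitrarily close to~$v_*$ such that $f=f_v$ maps~$X$ into its interior, and:
\begin{enumerate}
\item[1.] The map $f$ is topologically exact on $K=f(X)$ and has a unique acip~$\mu_f$. This measure is ergodic, is equivalent to Lebesgue measure on~$K$, and has a positive Lyapunov exponent. Lebesgue almost every orbit in~$X$ is equidistributed with respect to it.
\item[2.] For every small $\eps>0$ there is a unique stationary measure $\mu_{f,\eps}$.
\item[3.] One subsequence of $(\mu_{f,\eps_j})_j$ converges to~$\mu_f$, and another converges to the Dirac mass at a repelling fixed point of~$f$.
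\end{enumerate}
In particular, $f$ is not stochastically stable and has no zero-noise limit.
\end{main}

By part~1, the instability is not caused by a competing attractor. The map $f_{v_*}$ itself is postcritically finite and stochastically stable.

The mechanism is as follows. We create a small interval around the critical point~$1$, of length about $1/a$, whose return map is just past a saddle-node bifurcation. Orbits entering this \emph{trap} return to it about $a^{2/5}$ times, and spend most of that time near a repelling fixed point. Without noise the trap is entered at a rate of about $1/a$, so it carries little mass. We also aim the critical point~$0$ next to the trap, with its fold pointing away from it. The trap is designed to withstand noise of level $\eps=a^{-14/5}$. This noise blurs the fold, and lets the points within $\eps^{1/8}=a^{-7/20}$ of~$0$ fall into the trap with probability about $a^{-1/32}$. Since $7/20+1/32<2/5$, the trap then takes up almost all of the stationary measure.

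This argument needs critical points of different orders. We do not decide whether there is an example in the quadratic family, nor whether the condition $|Df^n(v)|\to+\infty$ implies stochastic stability.

\subsection{Organization}
In \S\ref{s:prelim} we describe the family and introduce inducing schemes. In \S\ref{s:main} we state two perturbation results, Theorems~\ref{t:A} and~\ref{t:B}, and deduce the theorem above from them. They are proved in \S\ref{s:proofs}. The transfer operator estimates are collected in Appendix~\ref{s:transfer}.

\subsection{Notes and references}
The strategy comes from the work of Coronel and Rivera-Letelier~\cite{CRL19} on geometric Gibbs states. They treat the postcritical itinerary as a free parameter, and write in it blocks that shadow periodic orbits at widely separated scales. Each block governs a window of temperatures, in which the Gibbs state concentrates on the shadowed orbit. Here the noise level takes the place of the distance to the critical temperature. The new ingredient is a block that is dominant at one noise level and negligible without noise.

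Traps of this kind were used by Johnson~\cite{Joh87} and by Hofbauer and Keller~\cite{HK90} to destroy the acip, and by Thunberg~\cite{Thu01} and Dobbs and Todd~\cite{DT23} to show that it depends discontinuously on the map. Our use of bounded variation follows Lasota and Yorke~\cite{LY73}, Keller~\cite{Kel82}, and Rychlik~\cite{Ryc83}. Induced maps with summable variation and no Markov property appear in~\cite{ALV09}.

\section{Preliminaries}\label{s:prelim}

We identify $f_v$ with $v$, and put $c_1=0$, $c_2=1$, $\ell_1=8$, and $\ell_2=2$. For $r>0$, let $U(r)$ be the closed $r$-neighborhood of $\{0,1\}$. Given a sequence $\omega=(\omega_n)$, put $\|\omega\|=\sup_n|\omega_n|$, and let $f^n_\omega$ be the map $x_0\mapsto x_n$ defined by~\eqref{e:chain}.

\subsection{The family}
Suppose $v_2\le0$ and $v_1\ge1$. Then $f=f_v$ is increasing on $(-\infty,0]$, decreasing on $[0,1]$, and increasing on $[1,+\infty)$. We call these intervals \emph{laps}. There is a unique fixed point $P=P(f)$ in $(0,1)$.

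All the critical points of~$f$ are real, so~$f$ has negative Schwarzian derivative, and so does every $f^n_\omega$ with $n\ge1$. We use this only in the following form, see~\cite[\S II.6]{dMvS93}:
\begin{equation}\label{e:convex}
1/|Df^n_\omega| \text{ is convex on each interval on which $Df^n_\omega$ does not vanish.}
\end{equation}

Let $u>1$ be the solution of $f(u)=P$. On the rectangle $[1,2]\times[-1,0]$, the function $f(v_2)-P$ is negative for $v_2=-1$ and positive for $v_2=0$. The function $f(v_1)-u$ is negative for $v_1=1$ and positive for $v_1=2$. By the Poincar\'e--Miranda theorem they have a common zero~$v_*$. For $f_*=f_{v_*}$ we have
$$v_2<0<P<1<u<v_1,\qquad 0\mapsto v_1\mapsto u\mapsto P,\qquad 1\mapsto v_2\mapsto P .$$

Fix a compact interval~$X$ slightly larger than $[v_2,v_1]$ on both sides. Fix also an open neighborhood $\cN_0$ of~$f_*$ such that, for every $f_v$ in~$\cN_0$, the interval $f_v(X)$ equals $[v_2,v_1]$, lies in the interior of~$X$, and contains $[0,1]$ in its interior.

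\subsection{Postcritically finite parameters}
Let $\cP$ be the set of maps in~$\cN_0$ for which the orbit of each critical value avoids the critical points and lands on~$P$. It contains~$f_*$. We use the following known facts about a map $f_0$ in~$\cP$.

\begin{enumerate}
\item[(F1)] The map $f_0$ uniformly expands a conformal metric of finite length on~$X$. Its density is bounded from below, and is bounded from above outside each neighborhood of the postcritical set. All periodic points in~$X$ are repelling. See~\cite[\S19]{Mil06}.
\item[(F2)] If $f_0^N(0)=f_0^N(1)=P(f_0)$, then $f\mapsto(f^N(0)-P(f),\,f^N(1)-P(f))$ has an invertible derivative at~$f_0$. This is transversality for polynomials with critical points of fixed multiplicities, see~\cite{Lev14,LSvS19}.
\item[(F3)] If Lebesgue measure on~$X$ is ergodic for~$f_0$, then $\mu_{f_0,\eps}$ converges to the acip of~$f_0$ as $\eps\to0$. This is a special case of the main theorem of~\cite{She13}. Indeed, $f_0$ has negative Schwarzian derivative, non-flat critical points, only repelling periodic points, and exponentially growing derivatives along the orbits of its critical values.
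\end{enumerate}

The six points $v_2,0,P,1,u,v_1$ define a Markov partition for~$f_*$. Its transition graph is irreducible and has cycles of lengths~$2$ and~$3$. Together with~(F1), this shows that $f_*$ is topologically exact on $f_*(X)$. We shrink $\cN_0$ so that $P(f)$ is repelling for every~$f$ in it.

\subsection{Inducing schemes}\label{ss:schemes}

\begin{defi}
A \emph{scheme} for~$f$ on a set $B\subset X$ is a family of compact intervals~$I$ in the closure of~$B$, together with integers $n(I)\ge1$, with the following properties. The intervals have disjoint interiors, cover $B\setminus\{0,1\}$, and form a locally finite family away from $\{0,1\}$. Moreover, $Df^{n(I)}$ does not vanish on~$I$. The \emph{cost} of the scheme is
$$\sum_I\Big(n(I)|I|+\max_I|Df^{n(I)}|^{-1}\Big).$$
\end{defi}

No Markov property is required. A scheme on $U(r)\setminus U(r')$ is finite. So it remains a scheme, with almost the same cost, after a small change of~$f$ or the addition of a small noise.

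\begin{lemm}\label{l:outer}
There is $c_0$ in $(0,1)$ such that for every small $r_0>0$ there is a finite partition of~$X$ into intervals~$E$, with integers $k(E)\ge0$, having the following property. For~$f$ close to~$f_*$ and $\|\omega\|$ small, each~$E$ satisfies one of the following conditions, which depends only on~$E$:
\begin{enumerate}
\item[(a)] $|Df_\omega^{k(E)}|\ge20$ on~$E$;
\item[(b)] $|Df_\omega^{k(E)}|\ge c_0$ on~$E$, and $f_\omega^{k(E)}(E)\subset U(r_0)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\cC$ be the set of points $x$ in~$X$ whose $f_*$-orbit meets $\{0,1\}$, for the first time at $k(x)\ge0$, and such that $|Df_*^j(x)|\le20$ for all $j\le k(x)$. By~(F1), $k(x)$ is bounded on~$\cC$, so $\cC$ is finite. Put $c_0=\frac12\min_{\cC}|Df_*^{k(x)}(x)|$.

An orbit that avoids $\{0,1\}$ either lands on~$P$, or is infinitely often outside a fixed neighborhood of the postcritical set. In both cases its derivative is unbounded. So every $x\notin\cC$ has an iterate with derivative larger than~$20$ in absolute value. The lemma follows by compactness.
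\end{proof}

Put $\eta_0=c_0/60$, and let $r_0$ be as in the lemma. A \emph{rule} is a family of intervals $I\subset U(r_0)$ with disjoint interiors, with integers $n(I)\ge1$, which may depend measurably on the noise~$\omega$, and such that
\begin{equation}\label{e:rule}
\sum_I\sup_I|Df_\omega^{n(I)}|^{-1}\le\eta_0\qquad\text{for every }\omega .
\end{equation}
A rule defines an \emph{induced step}. A point of~$E$ is first iterated $k(E)$ times. In case~(a) the step ends there. In case~(b) we take fresh noise, and iterate $n(I)$ more times if the point lies in an interval~$I$ of the rule. If it lies in none, the point is \emph{killed}. Let~$L$ be the transfer operator of the induced step with respect to Lebesgue measure, averaged over the noise. We allow $\eps=0$. We write $\Var$ for the total variation on~$\R$, and extend functions by zero outside~$X$.

The following two propositions are proved in Appendix~\ref{s:transfer}.

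\begin{prop}\label{p:LY}
For every small $r_0>0$ there are an open neighborhood $\cN\subset\cN_0$ of~$f_*$, constants $C_*$ and $n_*$, and a finite family $\cF$ of intervals such that the following properties hold for every $f$ in~$\cN$, every small $\eps\ge0$ (uniformly in~$f$), and every rule.
\begin{enumerate}
\item[1.] If $h$ is a probability density on~$X$ and $j\ge\log(1+\Var h)$, then $\Var L^jh\le C_*$. If moreover $\int L^jh\ge1/2$, then $L^jh\ge1/(4|X|)$ on some $\Omega$ in~$\cF$.
\item[2.] For every $\Omega$ in~$\cF$ and $\|\omega\|\le\eps$, the interval $f_\omega^{n_*}(\Omega)$ contains a fixed neighborhood of $[0,1]$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p:acip}
If $f$ in $\cN$ has a scheme on $U(r_0)$ of cost at most~$\eta_0$, then Lebesgue measure is ergodic for~$f$, and $f$ satisfies parts~1 and~2 of the Sensitive Dependence at Zero Noise. Suppose that a sequence of such maps $f_k$ converges to such a map~$f$, and that their schemes satisfy
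\begin{equation}\label{e:UI}
\lim_{M\to+\infty}\ \limsup_{k\to+\infty}\sum_{n(I)>M}n(I)|I|=0 .
\end{equation}
Then $\mu_{f_k}\to\mu_f$.
\end{prop}

\section{Main results}\label{s:main}

\subsection{Statements of main results}
The first theorem says that a certain perturbation has little effect without noise. The second says that it has a drastic effect at the noise level for which it is designed.

\begin{theoalph}[Small cost without noise]\label{t:A}
For every $f_0$ in~$\cP$ there are maps $f^\eps$ in~$\cP$, defined for all small $\eps>0$ and converging to~$f_0$ as $\eps\to0$, with the following property. For every $\eta>0$ there is $r(f_0,\eta)>0$ such that for every $r\le r(f_0,\eta)$ and every small~$\eps$, the map~$f^\eps$ has a scheme on $U(r)$ of cost less than~$\eta$.
\end{theoalph}

\begin{theoalph}[Concentration under noise]\label{t:B}
The maps $f^\eps$ and the numbers $r(f_0,\eta)$ can be chosen so that the following also holds. Let $r_0$ and $\cN$ be as in Proposition~\ref{p:LY}, let $f_0$ be in $\cP\cap\cN$, and let $\eta<\eta_0$ and $r\le\min\{r_0,r(f_0,\eta)\}$. Suppose that $f_0$ has a scheme on $U(r_0)\setminus U(r)$ of cost less than $\eta_0-\eta$. Then
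$$\mu_{f^\eps,\eps}\to\delta_{P(f_0)}\qquad\text{as }\eps\to0 .$$
\end{theoalph}

In Theorem~\ref{t:B} the stationary measure is unique for small~$\eps$, by Theorem~\ref{t:A} and Proposition~\ref{p:acip}.

\subsection{Proof of the Sensitive Dependence at Zero Noise assuming Theorems~\ref{t:A} and~\ref{t:B}}
Fix a distance $\operatorname{dist}$ inducing the weak* topology, and put $\eta_k=2^{-k-1}\eta_0$ for $k\ge1$. Choose a small $r_0\le r(f_*,\eta_1)$, and let $\cN$ be given by Proposition~\ref{p:LY}. Put $f_0=f_*$, and let $\mathcal V_0\subset\cN$ be an arbitrarily small compact neighborhood of~$f_*$.

We construct inductively maps $f_k$ in~$\cP$, radii $r_k\le\min\{r_{k-1}/2,\,r(f_k,\eta_{k+1})\}$, compact neighborhoods $\mathcal V_k\subset\mathcal V_{k-1}$ of~$f_k$ of diameter at most $1/k$, and terms $\eps_k^+,\eps_k^-<1/k$ of the sequence $(\eps_j)$, such that:
\begin{enumerate}
\item[(i)] $f_k$ has a scheme on $U(r_{k-1})$ of cost less than~$\eta_k$. Its restriction to $U(r_{k-1})\setminus U(r_k)$ is a scheme of cost less than $\eta_k$ for every map in~$\mathcal V_k$.
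\item[(ii)] For every map in~$\mathcal V_k$, every stationary measure at level $\eps_k^+$ is within $1/k$ of $\delta_{P(f_k)}$, and every stationary measure at level $\eps_k^-$ is within $1/k$ of $\mu_{f_k}$.
\end{enumerate}

Suppose this is done up to $k-1$. By~(i), the map $f_{k-1}$ has a scheme on $U(r_0)\setminus U(r_{k-1})$ of cost less than $\eta_0-\eta_k$. Apply Theorems~\ref{t:A} and~\ref{t:B} to $f_{k-1}$, with $\eta=\eta_k$ and $r=r_{k-1}$. For a small term $\eps_k^+$ of the sequence we obtain a map~$f_k$ in the interior of $\mathcal V_{k-1}$, with a scheme as in~(i), and with $\operatorname{dist}(\mu_{f_k,\eps_k^+},\delta_{P(f_k)})<1/k$.

The map $f_k$ has a scheme on $U(r_0)$ of cost less than~$\eta_0$. By Proposition~\ref{p:acip} and~(F3), we can choose $\eps_k^-$ with $\operatorname{dist}(\mu_{f_k,\eps_k^-},\mu_{f_k})<1/k$. Now choose~$r_k$. The restricted scheme is finite. For fixed~$\eps$, a limit of stationary measures of converging maps is stationary for the limit map. So (i) and~(ii) hold on a small neighborhood~$\mathcal V_k$ of~$f_k$.

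Let $f$ be the limit of the~$f_k$. The restricted schemes in~(i) together form a scheme for~$f$ on $U(r_0)$, of cost less than~$\eta_0$. So Proposition~\ref{p:acip} gives parts~1 and~2.

For each~$J$, the schemes of the maps $f_k$ with $k>J$ share one finite scheme on $U(r_0)\setminus U(r_J)$, and the rest costs less than $\sum_{j>J}\eta_j$. Thus \eqref{e:UI} holds, and $\mu_{f_k}\to\mu_f$. By~(ii), $\mu_{f,\eps_k^-}\to\mu_f$ and $\mu_{f,\eps_k^+}\to\delta_{P(f)}$. This proves part~3. \qed

\section{Proof of main results}\label{s:proofs}

Fix $f_0$ in~$\cP$. In this section, the positive constants $C$ and~$c$, and those implicit in $O(\cdot)$ and~$\asymp$, do not depend on~$\eps$. In \S\ref{ss:perturbation}, \S\ref{ss:A}, and part~1 of \S\ref{ss:B} they depend only on~$f_0$. We always take $\eps$ small.

\subsection{The perturbation}\label{ss:perturbation}
For $f$ close to~$f_0$, write $Df(P)=-\Lambda$, so that $\Lambda>1$. Let $g\colon[v_2,v_1]\to[0,1]$ be the inverse of $f|_{[0,1]}$. For $f=f_0$, every fixed point of the increasing map $g^2$ is attracting by~(F1). So there is only one, and all $g$-orbits converge to~$P$.

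Fix a compact interval $I_0\subset(v_2,v_1)$ containing $[0,1]$ in its interior. For $f$ close to~$f_0$, the linearizing coordinate
$$\kappa=\lim_{n\to+\infty}(-\Lambda)^n(g^n-P)$$
is an increasing analytic diffeomorphism on~$I_0$, and depends analytically on~$f$. It satisfies $\kappa(P)=0$ and $\kappa\circ g=-\kappa/\Lambda$. We write $\Lambda_0$ and $\kappa_0$ for these objects when $f=f_0$.

Fix $N$ with $f_0^N(c_1)=f_0^N(c_2)=P(f_0)$. For $x$ near~$c_i$ put
$$\xi_i(x)=\kappa(f^N(x))=t_i+b_i(x)(x-c_i)^{\ell_i},$$
where $b_i$ is analytic and does not vanish. By~(F2), the numbers $t_1$ and~$t_2$ are local coordinates on the parameter plane, centered at~$f_0$.

Let $W_i$ be the interval around~$c_i$ on which $|\xi_i-t_i|\le\delta$, where $\delta>0$ is a small constant. Near~$c_2$ we use the coordinate
$$y=\kappa(1)-\kappa(x),$$
which is positive to the left of~$c_2$. The coordinate of~$P$ is $y_P=\kappa(1)$. We take $\delta$ so small that $3\delta<y_P$, that $\kappa(I_0)$ contains the $2\delta$-neighborhood of $\kappa([0,1])$, and that $\{|y|\le2\delta\}\subset W_2$. The last condition can be met because $|W_2|$ is of order $\delta^{1/2}$.

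Given $\eps$, put
\begin{equation}\label{e:scales}
a=\eps^{-5/14},\quad T=\lfloor a^{2/5}\rfloor,\quad \sigma=a^2\eps=a^{-4/5},\quad s=a^{-1/100}.
\end{equation}
Let $\Gamma$ be a large constant, to be fixed in Lemma~\ref{l:gate}. Choose integers $m_1=p$ and $m_2=q$ such that $(-\Lambda_0)^{m_i}b_i<0$ and
\begin{equation}\label{e:pq}
a\le\Lambda_0^q<\Lambda_0^2\,a,\qquad \Gamma a^{-31/32}\le\Lambda_0^p\,\eps<\Lambda_0^2\,\Gamma a^{-31/32}.
\end{equation}
Then $q<p=O(\log a)$. We only consider parameters with $t_i=O(\Lambda_0^{-m_i})$. For these, $\Lambda-\Lambda_0=O(1/a)$, so $\Lambda^{m_i}/\Lambda_0^{m_i}\to1$ as $\eps\to0$. Define on~$W_i$
$$R_i(x)=\kappa(1)-(-\Lambda)^{m_i}\xi_i(x)=\alpha_i+\Lambda^{m_i}|\xi_i(x)-t_i|,$$
where $\alpha_i=R_i(c_i)$. Let $R$ be $R_2$ written as a function of~$y$. There is $A\asymp a$ such that on~$W_2$
\begin{equation}\label{e:R}
R(y)=\alpha_2+Ay^2(1+O(y)),\qquad R'(y)=2Ay(1+O(y)),\qquad R''>0 .
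\end{equation}
We take $\delta$ so small that the factors $1+O(y)$ are within $1/20$ of~$1$, and we put $Y=Ay$. When $\alpha_2=O(1/a)$, there is a unique $y_*>0$ with $R(y_*)=y_P$. It is a zero of~$\xi_2$, and $y_*\asymp a^{-1/2}$.

\begin{lemm}\label{l:parameter}
For every small $\eps$ there is a parameter $f^\eps$ as above such that
$$\alpha_1\asymp a^{-31/32},\qquad |A\alpha_2-1/4|\le C\sigma,\qquad R^4(\alpha_1)=R^{T-1}(0)=y_* ,$$
and the $R$-orbits of $\alpha_1$ and of~$0$ increase until they reach~$y_*$. The constants are independent of~$\Gamma$.
\end{lemm}

\begin{proof}
Put $\tau_i=(-\Lambda_0)^{m_i}t_i$. As $\eps\to0$, the map $(\tau_1,\tau_2)\mapsto(\alpha_1,\alpha_2)$ converges to $(\kappa_0(1)-\tau_1,\kappa_0(1)-\tau_2)$ in the $C^1$ topology on bounded sets. So we can use $(\alpha_1,\alpha_2)$ as coordinates on the rectangle $[0,\kappa_0(1)/2]\times[0,C_0/a]$. Here $C_0$ is a constant with $AC_0/a\ge2$.

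Put $z_1=y_*$, and for $j\le4$ let $z_{j+1}>0$ solve $R(z_{j+1})=z_j$. By~\eqref{e:R} we have $z_j\asymp a^{2^{-j}-1}$. Define an increasing function $\widehat R$ by $\widehat R=R$ on $[0,y_*]$ and $\widehat R(y)=y+y_P-y_*$ for $y\ge y_*$.

The function $\alpha_1-z_5$ is negative for $\alpha_1=0$ and positive for $\alpha_1=\kappa_0(1)/2$. The function $\widehat R^T(0)-y_P$ is negative for $\alpha_2=0$. It is positive for $\alpha_2=C_0/a$. Indeed, if $Y\ge2$ then $AR(y)\ge Y^{3/2}$, so from there the orbit passes~$y_*$ in $O(\log a)$ steps. By the Poincar\'e--Miranda theorem the two functions have a common zero, which we call~$f^\eps$. It satisfies $\alpha_1=z_5$ and $0<R(0)<\dots<R^{T-1}(0)=y_*$. In particular $R(y)>y$ on $[0,y_*]$.

Put $\gamma=A\alpha_2-1/4$. For $0\le Y\le2$, one application of~$R$ increases~$Y$ by
$$\gamma+(Y-1/2)^2+O(1/a).$$
Taking $Y=1/2$ gives $\gamma\ge-C/a$. If $\gamma\ge\sigma$, then the orbit of~$0$ passes $Y=2$ in $O(\gamma^{-1/2})$ steps, and reaches $y_*$ in $O(\log a)$ more. Hence $T\le C\gamma^{-1/2}+C\log a$, and so $\gamma\le C\sigma$.
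\end{proof}

From now on $f=f^\eps$. Note that $f^\eps\to f_0$ as $\eps\to0$. We write $x_n=f_\omega^n(x)$, where $\|\omega\|\le\eps$.

\begin{lemm}\label{l:passage}
Let $x$ be in~$W_i$ and let $m\ge0$. Suppose that $w=(-\Lambda)^m\xi_i(x)$ is within~$\delta$ of $\kappa([0,1])$, and that $\omega=0$ or $m\le p$. Then:
\begin{enumerate}
\item[1.] For $0<j<N$, the point $x_j$ lies in the same lap as $f_0^j(c_i)$. For $0\le j<m$, the point $x_{N+j}$ lies in $(0,1)$, and $|x_{N+j}-P|\le C\Lambda^{j-m}$.
\item[2.] We have $\kappa(x_{N+m})=w+O(\Lambda^m\|\omega\|)$ and
$$\partial_x\kappa(x_{N+m})=\big(1+O((m+1)\|\omega\|)\big)(-\Lambda)^m\xi_i'(x).$$
Moreover, $|\partial_{\omega_j}\kappa(x_{N+m})|\asymp\Lambda^{m-j}$ for $0\le j<N+m$, with constants independent of~$\Gamma$.
\end{enumerate}
\end{lemm}

\begin{proof}
The points $x_1,\dots,x_{N-1}$ stay close to the postcritical set of~$f_0$, where $Df$ does not vanish. So the first $N$ steps give $\kappa(x_N)=\xi_i(x)+O(\|\omega\|)$, and the noise changes their derivative by a factor $1+O(\|\omega\|)$.

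Without noise, the following points are $g^{m-j}(\kappa^{-1}(w))$. For $j<m$ they lie in the compact subset $g(I_0)$ of $(0,1)$. In the coordinate~$\kappa$, a noisy step from a point of $(0,1)$ is multiplication by $-\Lambda$ plus an error $O(\|\omega\|)$, and its derivative is $-\Lambda(1+O(\|\omega\|))$. The error accumulated at time $N+j$ is $O(\Lambda^j\|\omega\|)$, which tends to~$0$ by~\eqref{e:pq}. The assertions follow by induction on~$j$ and the chain rule.
\end{proof}

We call an orbit segment $x_0,\dots,x_{N+m}$ as in Lemma~\ref{l:passage} a \emph{passage}. By Lemmas~\ref{l:parameter} and~\ref{l:passage}, both critical orbits of~$f$ reach the point $y=y_*$, and then~$P$, without meeting a critical point. Thus $f^\eps$ is in~$\cP$.

Let $x$ be in~$W_i$, and put $d=|x-c_i|$. The \emph{standard passage} of~$x$ is the one where~$m$ is the largest integer $m\le m_i$ with $\Lambda^m|\xi_i(x)-t_i|\le\delta$. It is a passage, because $(-\Lambda)^mt_i$ lies in $\kappa([0,1])$ for all $m\le m_i$. There are two cases.

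If $m<m_i$, the passage is \emph{incomplete}. Then $\Lambda^md^{\ell_i}\asymp1$, so
\begin{equation}\label{e:incomplete}
|Df_\omega^{N+m}(x)|\ge c/d\qquad\text{and}\qquad N+m\le C\log(1/d).
\end{equation}

If $m=m_i$, the passage is \emph{complete}. Then $d\le C\Lambda^{-m_i/\ell_i}\le Ca^{-1/5}$. The passage ends in~$W_2$, at a point with coordinate $y=R_i(x)+O(\Lambda^{m_i}\|\omega\|)$.

A complete passage starting in~$W_2$ is called a \emph{loop}. Let $y$ and $y'$ be the coordinates of its endpoints, and put $Y=Ay$ and $Y'=Ay'$. By~\eqref{e:R} and Lemmas~\ref{l:parameter} and~\ref{l:passage},
\begin{align}
Y'&=\tfrac14+Y^2+O(\sigma), & dY'/dY&=2Y(1+O(1/a)) &&\text{if }|Y|\le2;\label{e:inside}\\
Y'&\ge|Y|^{3/2}, & |dY'/dY|&\ge Y'/|Y| &&\text{if }|Y|\ge2.\label{e:outside}
\end{align}
In particular $y'>0$, and a point with $|Y|\ge2$ makes $O(\log a)$ consecutive loops.

\subsection{Proof of Theorem~\ref{t:A}}\label{ss:A}
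In this subsection $\omega=0$, except in Lemma~\ref{l:count}. Let $Z=\{x\in W_2:|Y|\le2\}$.

\begin{lemm}\label{l:expansion}
For $x$ in $W_i\setminus\{c_i\}$ and $d=|x-c_i|$, there is a time~$n$ with $|Df^n(x)|\ge c/d$, reached by some complete passages followed by one more passage. It satisfies $n\le CT\log(1/d)$ if $x\in Z$, and $n\le C\log^2(1/d)$ otherwise.
\end{lemm}

\begin{proof}
By~\eqref{e:incomplete} we can assume that the standard passage of~$x$ is complete. Then $\log a\le C\log(1/d)$. Put $y_1=R_i(x)$ and $\hat y_1=\alpha_i$, so that $y_1>\hat y_1$. The first passage has derivative at least $c(y_1-\hat y_1)/d$ in absolute value.

As long as the standard passage of~$y_j$ is complete, put $y_{j+1}=R(y_j)$ and $\hat y_{j+1}=R(\hat y_j)$. Let $J$ be the last index so defined. We have $y_j>\hat y_j>0$ throughout. The standard passage of a point with $y\ge y_*$ is incomplete, so $\hat y_J\le y_*$. Hence $J\le T$ by Lemma~\ref{l:parameter}, and $J=O(\log a)$ if $x\notin Z$.

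By the convexity of~$R$,
$$R'(\hat y_j)\le\frac{y_{j+1}-\hat y_{j+1}}{y_j-\hat y_j}\le R'(y_j).$$
The right inequality shows that the derivative from~$x$ to~$y_J$ is at least $c(y_J-\hat y_J)/d$. The left one, with $R'(\hat y_j)\ge1/3$, gives $y_J-\hat y_J\ge c\,3^{-J}d^8$.

If $y_J\ge2\hat y_J$, we end with the standard passage of~$y_J$. By~\eqref{e:incomplete} its derivative is at least $c/y_J$, and the total derivative is at least $c/d$.

Suppose that $y_J<2\hat y_J$. Since the standard passage of~$y_J$ is incomplete, $y_J\ge ca^{-1/2}$. The points preceding~$y_*$ in the orbit of~$\hat y_1$ are $O(a^{-3/4})$, so $\hat y_J=y_*$. Therefore $|\xi_2|\asymp(y_J-y_*)y_*$ at the point~$y_J$. We end with the passage of~$y_J$ for which $m$ is the largest integer with $\Lambda^m|\xi_2|\le\delta$. Its derivative is comparable to $\Lambda^my_*\asymp1/(y_J-\hat y_J)$. Again the total derivative is at least $c/d$.

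In both cases the last passage has length $O(J+\log(1/d))$, and each of the others has length $O(\log a)$. This gives the bounds on~$n$.
\end{proof}

The next lemma is also used with noise, so we state it for a general~$\omega$.

\begin{lemm}\label{l:count}
Fix $\omega$, a number $\Theta>0$, an interval $B\subset W_i$ lying on one side of~$c_i$, and an interval~$D$, possibly empty. For $x$ in~$B$ let $n(x)$ be the least $n\ge1$ such that $|Df^n_\omega(x)|\ge\Theta$ or $x_n\in D$. Suppose that $n(x)\le M$ on~$B$, and that the orbit up to time~$n(x)$ consists of complete passages followed by an initial part of one more passage. Then $B$ is a union of at most $CM^2$ disjoint intervals, on each of which $n(x)$ is constant and the condition $x_{n(x)}\in D$ holds everywhere or nowhere.
\end{lemm}

\begin{proof}
Fix $n\le M$, and consider points with $n(x)=n$. By Lemma~\ref{l:passage}, the sequence of laps visited before time~$n$ is determined by two data. These are the number of complete passages, and the side of~$c_2$ on which the first one ends. So there are $O(M^2)$ pairs consisting of a time~$n$ and such a sequence.

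Each pair defines an interval on which $f^n_\omega$ is monotone. Within it, the set $\{|Df_\omega^n|\ge\Theta\}$ is an interval by~\eqref{e:convex}, and so is $\{x_n\in D\}$. Cut~$B$ at the endpoints of all these intervals.
\end{proof}

To prove Theorem~\ref{t:A}, divide $U(r)\setminus\{0,1\}$ into intervals~$B$ on which $2^{-k-1}\le d\le2^{-k}$, cutting also at the endpoints of~$Z$. There are boundedly many of them for each~$k$. Apply Lemma~\ref{l:count} to each one, with $D=\emptyset$, with $\Theta=c2^k$, and with $M$ given by Lemma~\ref{l:expansion}. The closures of the resulting non-degenerate intervals form a scheme on~$B$, of cost at most $CM^22^{-k}$. The total cost is at most
$$C\sum_{2^{-k}\le2r}k^42^{-k}+CT^2\sum_{2^{-k}\le C/a}k^22^{-k}.$$
The first term is independent of~$\eps$ and tends to~$0$ with~$r$. The second is $O(a^{-1/5}\log^2a)$. This proves Theorem~\ref{t:A}. \qed

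\subsection{Proof of Theorem~\ref{t:B}}\label{ss:B}
Define the \emph{trap}~$D$ and the \emph{gate}~$G$ by
$$D=\{x\in W_2:|Y|\le\tfrac12+s\},\qquad G=\{|x|\le\theta\eps^{1/8}\},$$
where $\theta>0$ is a small constant. We first show that the gate leads into the trap, and that the trap retains orbits.

\begin{lemm}\label{l:gate}
If $\Gamma$ is large and $\theta$ is small, then the following properties hold.
\begin{enumerate}
\item[1.] From every point of~$G$, the chain satisfies $|Y|\le1/4$ at time $N+p$ with probability at least $ca^{-1/32}$.
\item[2.] Whatever the noise, a point of~$D$ makes at least $c/s$ consecutive loops, and a point with $|Y|\le1/4$ makes at least $cT$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $x$ in~$G$ the standard passage is complete. Let $y(\omega)$ be the coordinate of its endpoint. By Lemma~\ref{l:passage} there are constants $c'$ and~$C'$, independent of $\Gamma$ and~$\theta$, with
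$$|\partial_{\omega_0}y|\ge c'\Lambda^p\qquad\text{and}\qquad|\partial_{\omega_j}y|\le C'\Lambda^{p-j}.$$
We have $0\le y(0)\le\alpha_1+C\theta^8\Lambda^p\eps$. By Lemma~\ref{l:parameter} and~\eqref{e:pq}, we can fix $\Gamma$ and~$\theta$ so that $y(0)\le c'\Lambda^p\eps/4$.

Choose constants $j_0$ and $\zeta>0$ such that
$$C'\Big(\zeta\sum_{1\le j<j_0}\Lambda^{-j}+\sum_{j\ge j_0}\Lambda^{-j}\Big)\le c'/4 .$$
The event that $|\omega_j|\le\zeta\eps$ for $1\le j<j_0$ has probability $\zeta^{j_0-1}$. On this event, as $\omega_0$ ranges over $[-\eps,\eps]$, the value $y(\omega)$ covers the interval $|y|\le c'\Lambda^p\eps/2$. This interval contains $\{|Y|\le1/4\}$. So the conditional probability of $|Y|\le1/4$ is at least $c/(A\Lambda^p\eps)\asymp a^{-1/32}$. This proves part~1.

For part~2 put $u=|Y|-1/2$. By~\eqref{e:inside}, a loop with $|Y|\le2$ replaces~$u$ by
\begin{equation}\label{e:u}
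u+u^2+O(\sigma).
\end{equation}
The function $u+u^2$ is increasing on $[-1/2,+\infty)$. Let $b$ satisfy $\sigma^{1/2}\le b\le1/2$, and suppose that $u\le b$ initially. By induction, after $j$ loops we have $u\le b+Cjb^2\le2b$, as long as $j\le1/(Cb)$. Take $b=s$ and $b=\sigma^{1/2}$, respectively.
\end{proof}

The rest of the proof has three parts. In part~1 we build a rule whose killed points end up in $D\cup G$. In part~2 we use it to define a cycle of large expected length. In part~3 we show that a cycle is spent mostly near~$P$.

\partn{1}
Let $x$ be in $W_i\setminus(D\cup G)$, and put $d=|x-c_i|$. We claim that, for every~$\omega$, the successive standard passages of~$x$ lead to a time $n\ge1$ at which
\begin{equation}\label{e:dichotomy}
x_n\in D\qquad\text{or}\qquad|Df_\omega^n(x)|\ge c/d .
\end{equation}
Moreover, $n\le C\log(1/d)$ if the first passage is incomplete, and $n\le Cs^{-2}\log(1/d)$ otherwise. The incomplete case is~\eqref{e:incomplete}, so assume the first passage is complete.

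Suppose $i=2$. While $1/2+s<|Y|\le2$, each loop increases $|Y|$ by at least $s^2/2$, by~\eqref{e:u}. Its derivative is at least~$1$ in absolute value, by~\eqref{e:inside}. So after $O(s^{-2})$ loops we reach a point with $|Y|\ge2$, whose coordinate~$y$ is comparable to~$d$. By~\eqref{e:outside}, the next $O(\log a)$ loops lead to a point~$y'$ whose standard passage is incomplete, with derivative at least $|y'/y|$. That last passage has derivative at least $c/|y'|$. The total is at least $c/d$.

Suppose $i=1$. The first passage has derivative comparable to $\Lambda^pd^7$. Since $d\ge\theta\eps^{1/8}$ and $\alpha_1\le C\Lambda^p\eps$, it ends at a point with
$$|y|\le\alpha_1+C\Lambda^pd^8+C\Lambda^p\eps\le C\Lambda^pd^8 .$$
If this point is in~$D$, we are done. Otherwise the case $i=2$ gives a further factor $c/|y|$, and the total is at least $c/d$. This proves the claim.

Now apply Lemma~\ref{l:count} on each dyadic interval of $U(r)\setminus(D\cup G)$, with $\Theta=c2^k$. Keep those intervals~$I$ on which $x_{n(x)}\notin D$. They satisfy
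$$\sum_I\sup_I|Df_\omega^{n(I)}|^{-1}\le C\sum_{2^{-k}\le2r}k^22^{-k}+Cs^{-4}\sum_{2^{-k}\le Ca^{-1/5}}k^22^{-k}.$$
The second term is $O(a^{-4/25}\log^2a)$. Reducing $r(f_0,\eta)$ if necessary, the right side is less than~$\eta$ for small~$\eps$.

Add to these intervals the finite scheme on $U(r_0)\setminus U(r)$ given by the hypothesis. For small~$\eps$ we obtain a rule in the sense of~\eqref{e:rule}. The time $n(x)$ is a stopping time. So iterating the induced step is the same as observing the chain~\eqref{e:chain} at stopping times. A killed point lies in $D\cup G$, or it enters~$D$ at time~$n(x)$. In the latter case we follow it until that time.

\partn{2}
Starting from any point of~$X$, we define a \emph{cycle} as follows. Make one step of the chain. The new point has a density of variation~$1/\eps$. Then make $j_\eps=\lceil\log(1+1/\eps)\rceil$ induced steps, stopping earlier if the point is killed. If it is never killed, make $n_*$ more steps of the chain. Finally:
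\begin{itemize}
\item If the point is now in~$D$, follow it for $\lfloor c/s\rfloor$ loops.
\item If it is in~$G$, follow it for $N+p$ steps. If then $|Y|\le1/4$, follow it for $\lfloor cT\rfloor$ loops.
\item Otherwise stop.
\end{itemize}
Here $c$ is the constant of Lemma~\ref{l:gate}. The length~$S$ of the cycle is a bounded stopping time.

If the probability of being killed is at least $1/2$, then Lemma~\ref{l:gate} gives
$$\mathbb E[S]\ge c\min\{1/s,\;a^{-1/32}T\}.$$
Otherwise, by part~1 of Proposition~\ref{p:LY}, the surviving point has density at least $1/(4|X|)$ on some~$\Omega$ in~$\cF$. By part~2 of the same proposition, $f^{n_*}_\omega(\Omega)$ contains~$G$ for every~$\omega$. The maps $f_\omega^{n_*}$ are uniformly Lipschitz, so the point reaches~$G$ with probability at least $c\eps^{1/8}=ca^{-7/20}$. Therefore
$$\mathbb E[S]\ge c\,a^{-7/20}a^{-1/32}\,T\ge c\,a^{3/160}.$$
In both cases, and for every starting point,
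\begin{equation}\label{e:long}
\mathbb E[S]\ge c\,a^{1/100}.
\end{equation}

\partn{3}
Fix $\beta>0$, and call a time~$n$ \emph{bad} if $|x_n-P|>\beta$. By part~1 of Lemma~\ref{l:passage}, the number of bad times in a passage is bounded in terms of~$\beta$.

Apart from loops, each induced step contains a bounded number of steps of the chain and at most two passages. The same is true of the end of the cycle. Each loop has length $N+q$. So the number~$S_{\rm bad}$ of bad times in a cycle is at most $C_\beta(j_\eps+S/q)$, where $C_\beta$ is independent of~$\eps$. We have $j_\eps=O(\log a)$ and $q\to+\infty$. By~\eqref{e:long}, there is $\chi(\eps)$ tending to~$0$ with~$\eps$ such that, for every starting point,
$$\mathbb E[S_{\rm bad}]\le\chi(\eps)\,\mathbb E[S].$$

Start the chain from its stationary measure, and run cycles until the total time is at least~$n$. Summing the last inequality over these cycles, by the strong Markov property, gives
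$$n\,\mu_{f,\eps}(\{|x-P|>\beta\})\le\chi(\eps)\,(n+\max S).$$
Letting $n\to+\infty$, we get $\mu_{f,\eps}(\{|x-P|>\beta\})\le\chi(\eps)$. Since $\beta$ is arbitrary and $P(f^\eps)\to P(f_0)$, this proves Theorem~\ref{t:B}. \qed

\appendix
\section{Estimating transfer operators}\label{s:transfer}

\subsection{Proof of Proposition~\ref{p:LY}}
Let $F=f_\omega^n$ satisfy $|DF|\ge\Theta$ on an interval~$I$, and let $L_I$ be the transfer operator of $F|_I$. By~\eqref{e:convex}, the variation of $\mathbf 1_I/|DF|$ is at most $4/\Theta$. Hence
$$\Var L_Ih=\Var(h\mathbf 1_I/|DF|)\le\big(\Var_Ih+4\sup_I|h|\big)/\Theta .$$
We have $\sup_I|h|\le\Var_Ih+\|h\|_1/|I|$, and also $\sup|h|\le\frac12\Var h$. So
\begin{equation}\label{e:var}
\Var L_Ih\le\big(5\Var_Ih+4\|h\|_1/|I|\big)/\Theta
\qquad\text{and}\qquad
\Var L_Ih\le3\Var h/\Theta .
\end{equation}

By the second inequality and~\eqref{e:rule}, the transfer operator of a rule multiplies the variation by at most $3\eta_0=c_0/20$. Apply the first inequality to each interval~$E$ of Lemma~\ref{l:outer}, with $\Theta=20$ in case~(a) and $\Theta=c_0$ in case~(b). Summing over~$E$ and averaging over the noise gives
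$$\Var Lh\le\tfrac14\Var h+C\|h\|_1 ,$$
where $C$ depends only on the partition. Since $L$ does not increase the $L^1$ norm, the first assertion of part~1 holds with $C_*=1+4C/3$.

Let $\cF$ be a partition of~$X$ into equal intervals, of length less than $1/(4C_*)$ and less than $1/2$. If $\Var h\le C_*$ and $\int h\ge1/2$, then $\sum_{\Omega\in\cF}|\Omega|\inf_\Omega h\ge1/4$. This gives the second assertion of part~1.

Since $f_*$ is topologically exact, there is $n_*$ such that $f_*^{n_*}(\Omega)=f_*(X)$ for every $\Omega$ in~$\cF$. Part~2 follows by continuity, for $\cN$ and~$\eps$ small. \qed

\subsection{Proof of Proposition~\ref{p:acip}}
Take $\eps=0$ and use the scheme as a rule. The induced step is then a map $F=f^\tau$, defined almost everywhere, with $|DF|\ge20$. Its transfer operator~$L$ preserves integrals. The inducing time~$\tau$ is Lebesgue integrable, because the cost is finite and the branches of type~(b) have derivative at least~$c_0$. Put $K=f(X)$. By Proposition~\ref{p:LY}, $f^{n_*+1}(\Omega)=K$ for every $\Omega$ in~$\cF$.

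\partn{1}
Let $I\subset K$ be a non-degenerate interval. By Proposition~\ref{p:LY} applied to $\mathbf 1_I/|I|$, the set $\bigcup_nf^n(I)$ contains almost every point of some $\Omega$ in~$\cF$. So it is dense in~$K$, and $f$ is transitive on~$K$.

A transitive interval map is either topologically mixing, or exchanges two subintervals that split its domain~\cite[Chapter~2]{Rue17}. We may take the intervals of~$\cF$ shorter than $1/4$. In the second case, one of the two subintervals would then contain an element of~$\cF$, which is impossible. So $f$ is mixing. Hence some $f^n(I)$ contains an element of~$\cF$, and $f$ is topologically exact on~$K$.

\partn{2}
Let $H\subset X$ satisfy $f^{-1}(H)\cap X=H$ and $\Leb(H)>0$. Given $\beta>0$, take an interval~$I$ with $\Leb(I\setminus H)\le\beta|I|$, and put $h=\mathbf 1_I/|I|$. Then $\int_{X\setminus H}L^jh\le\beta$ for all~$j$. So $\Leb(\Omega\setminus H)\le4|X|\beta$ for some $\Omega$ in~$\cF$. Since $\cF$ is finite, $H$ has full measure in one of its elements, hence in~$K$ and in~$X$. Thus Lebesgue measure is ergodic.

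\partn{3}
By Helly's theorem, $L$ has an invariant probability density~$h$ with $\Var h\le C_*$. The measure
\begin{equation}\label{e:spread}
\sum_{n\ge0}f^n_*\big(h\mathbf 1_{\{\tau>n\}}\Leb\big)
\end{equation}
is finite, invariant and absolutely continuous, and has mass at least~$1$. Let $\mu_f$ be its normalization. By part~2, it is ergodic, its basin has full measure, and it is the only acip.

Since $h$ is bounded from below on some~$\Omega$ in~$\cF$, and $f^{n_*+1}(\Omega)=K$, the measure $\mu_f$ is equivalent to Lebesgue measure on~$K$. We have $|DF^j|\ge20^j$, and the Birkhoff averages of~$\tau$ under~$F$ have a finite limit $h\Leb$-almost everywhere. So the Lyapunov exponent of~$\mu_f$ is positive.

\partn{4}
Let $\eps>0$ be small. Stationary measures exist by compactness. By exactness, for every~$x$ the interval $(f(x)-\eps,f(x)+\eps)$ contains a point that is eventually mapped to~$P$. So from every point the chain reaches, with positive probability, a point~$x'$ with $|f(x')-P|<\eps/2$. It follows that every stationary measure dominates a positive multiple of Lebesgue measure on $(P-\eps/2,P+\eps/2)$. Distinct ergodic stationary measures are mutually singular, so there is only one.

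\partn{5}
Finally, let $f_k\to f$ satisfy~\eqref{e:UI}. The densities in~\eqref{e:spread} are bounded by~$C_*$, uniformly in~$k$. By~\eqref{e:UI}, for large $M$ and~$k$ the terms with $n\ge M$ have arbitrarily small total mass. The other terms are dominated by $C_*\sum_{n<M}(f_k^n)_*\Leb$. This converges to the absolutely continuous measure $C_*\sum_{n<M}f^n_*\Leb$. So every accumulation measure of $(\mu_{f_k})$ is absolutely continuous. It is also $f$-invariant, and is therefore equal to~$\mu_f$. \qed

\end{document}
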